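\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist{nolistsep}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}\newcommand{\cG}{\mathcal G}
\newcommand{\hk}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\claim}[2]{\medskip\noindent\textbf{Claim #1.} \textsl{#2}\medskip}
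\renewcommand{\epsilon}{\varepsilon}

\title{\bfseries Nilfactors are characteristic for all sequences with uniformly distributed differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider multiple ergodic averages along sequences that are subject to no growth, smoothness or algebraic condition. Let $a_0=0,a_1,\ldots,a_k$ be real sequences such that $\xi(a_i(n)-a_j(n))$ is uniformly distributed mod $1$ whenever $\xi\ne0$ and $i\neq j$. (A weaker condition, which also admits polynomials and primes, suffices.) We prove that
\begin{itemize}
\item in every measure preserving system, the maximal pro-nilfactor is characteristic for the averages of $T^{\fl{a_1(n)}}f_1\cdots T^{\fl{a_k(n)}}f_k$; and
\item mean convergence and averaged multiple recurrence along $a_1,\ldots,a_k$ hold in all systems as soon as they hold in nilsystems.
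\end{itemize}
Nothing is assumed about the joint distribution of the sequences, or about their distribution in nilmanifolds.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Equidistribution theorems on nilmanifolds, such as those of Frantzikinakis \cite{Fra09} and Richter \cite{Ric23} for functions from a Hardy field, are proved in order to understand the averages
\begin{equation}\label{avg}
\frac1N\sum_{n=1}^N T^{\fl{a_1(n)}}f_1\cdots T^{\fl{a_k(n)}}f_k .
\end{equation}
Before they can be applied, one has to know that \eqref{avg} is governed by the nilsystems among the factors of the given system. So far this has been established for one class of sequences at a time, using the particular form of the sequences. We show that it follows from a condition on the Weyl sums of the differences $a_i-a_j$ alone. Our main results are Theorems \ref{A} and \ref{B}.

A \emph{system} is a standard probability space $(X,\mu)$ with an invertible measure preserving map $T$. We write $Tf=f\circ T$ and $e(x)=e^{2\pi ix}$. A \emph{nilsystem} is a translation on a nilmanifold with Haar measure. Let $\hk{\cdot}_r$ be the Host--Kra seminorms and $\cZ_r(X)$ the Host--Kra factors \cite{HK05a}, so that $\hk f_{r+1}=0$ if and only if $f\perp\cZ_r(X)$.

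\begin{Definition}
The \emph{maximal pro-nilfactor} of $X$ is $\cZ(X)=\bigvee_r\cZ_r(X)$. A bounded function is \emph{uniform} if it is orthogonal to $\cZ(X)$.
\end{Definition}

For ergodic $X$, the factor $\cZ(X)$ is an inverse limit of nilsystems. It is characteristic for linear iterates by the work of Host and Kra \cite{HK05a} and Ziegler \cite{Zie07}. The following theorem summarizes two important extensions. Here and below $a_0=0$.

\begin{Theorem}[\cite{HK05b,Lei05}; \cite{Tsi23}, following \cite{Fra10,BMR24}]\label{known}
Suppose that $a_1,\ldots,a_k$ are integer polynomials with $a_i-a_j$ non-constant for $0\le i<j\le k$, or logarithmico-exponential functions of polynomial growth with $|a_i(t)-a_j(t)|/\log t\to\infty$ for $0\le i<j\le k$. Then there is $r$ such that \eqref{avg} tends to $0$ in $L^2$ whenever $\hk{f_i}_r=0$ for some $i$.
\end{Theorem}

The proofs rest on Bergelson's PET induction \cite{Ber87}, which needs the sequences to become trivial after finitely many differencing steps. The versions along primes \cite{FHK07,WZ12,KT26} use in addition the Gowers uniformity of the von Mangoldt function. Outside such classes no general method has been available; see \cite[\S2.6]{Fra16}. For this reason, control by nilfactors appears as a separate hypothesis in general criteria such as that of \cite{Fra23}.

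We work with the following condition on real sequences $a_0=0,a_1,\ldots,a_k$.

\medskip\noindent\textbf{Property (W):} There is $m\in\N$ such that for all $0\le i<j\le k$,
\[
\sum_{\xi\in\R}\frac1{1+\xi^2}\,\limsup_{N\to\infty}\Big|\frac1N\sum_{n=1}^N e\big(\xi(a_i(n)-a_j(n))\big)\Big|^m<\infty .
\]

\begin{Main}\label{A}
Let $a_1,\ldots,a_k\colon\N\to\R$ satisfy Property (W). Let $X$ be any system and $f_0,\ldots,f_k\in L^\infty(X)$.
\begin{enumerate}[label=(\roman*)]
\item If one of $f_0,\ldots,f_k$ is uniform, then
\[
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\Big|\int f_0\cdot T^{\fl{a_1(n)}}f_1\cdots T^{\fl{a_k(n)}}f_k\,d\mu\Big|=0 .
\]
\item If one of $f_1,\ldots,f_k$ is uniform, then
\[
\lim_{N\to\infty}\ \sup_{|c_n|\le1}\Big\|\frac1N\sum_{n=1}^N c_n\,T^{\fl{a_1(n)}}f_1\cdots T^{\fl{a_k(n)}}f_k\Big\|_2=0 .
\]
\end{enumerate}
\end{Main}

Property (W) is checked one difference $a=a_i-a_j$ at a time. It holds if each difference is of one of the following types.
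\begin{itemize}
\item Every non-zero multiple of $a$ is uniformly distributed mod $1$. An example of superpolynomial growth is $c\exp((\log n)^\beta)$ with $c\ne0$ and $1<\beta<3/2$ \cite{Kar71}.
\item $a$ is a non-constant integer polynomial, evaluated at $n$ or at the $n$-th prime. By the estimates of Weyl, Vinogradov and Hua (see \cite{Hua65}), the limsup vanishes for irrational $\xi$, and is $O(q^{-\delta})$ for some $\delta>0$ if $\xi$ has denominator $q$.
\item $a$ belongs to a Hardy field, has polynomial growth, and $|a(t)|/\log t\to\infty$. By \cite{Bos94} the limsup vanishes unless $\xi a=p+O(\log t)$ with $p\in\mathbb Q[t]$. Then it is at most the modulus of the mean of $e(p(n))$, and the previous bound applies.
\end{itemize}
Thus for polynomials, primes and Hardy sequences alike, one-dimensional exponential sums are the only input needed to reach $\cZ(X)$. Other methods of summation, such as the $W$-averages of \cite{Ric23}, are covered by Theorem \ref{C} below.

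Our second result says that the analysis on nilmanifolds is all that remains to be done.

\begin{Main}\label{B}
Let $a_1,\ldots,a_k$ satisfy Property (W). Each of the following statements holds for all systems if and only if it holds for all ergodic nilsystems.
\begin{enumerate}[label=(\roman*)]
\item The averages \eqref{avg} converge in $L^2$ for all bounded $f_1,\ldots,f_k$.
\item For every set $A$ of positive measure,
\[
\liminf_{N\to\infty}\frac1N\sum_{n=1}^N\mu\big(A\cap T^{-\fl{a_1(n)}}A\cap\ldots\cap T^{-\fl{a_k(n)}}A\big)>0 .
\]
\end{enumerate}
\end{Main}

Whether nilsystems decide convergence and recurrence along general sequences is asked in \cite{Fra16}. Theorem \ref{B} gives a positive answer for a single transformation, under Property (W) and with nilsystems of all steps.

\begin{Remark}
Some condition on the differences is necessary. Applied to Gaussian systems, Theorem \ref{A}(i) forces $\widehat\sigma(\fl{a_i(n)}-\fl{a_j(n)})\to0$ in density for every symmetric continuous measure $\sigma$. Moreover, the decay in Property (W) cannot simply be dropped: Proposition \ref{example} shows that it is not enough for the Weyl sums to vanish at all irrational $\xi$. On the other hand, unlike Theorem \ref{known}, Theorem \ref{A} gives no bound on the step of the nilsystems involved.
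\end{Remark}

\begin{Remark}
The proof has to use a special feature of the group $\Z$. The multiplicative group of $\overline{\mathbb F}_p$ has a mixing action on the dual of the additive group. For $x$ uniform in $\mathbb F_{p^{N!}}\setminus\{0,-1\}$, every non-trivial character has mean $o(1)$ on the ratio of any two of $1,x,-1-x$. Yet these three elements sum to zero, which gives a triple correlation identically equal to $1$.
\end{Remark}

The proof has two parts, and neither uses PET induction. The first passes from an arbitrary system to its distal factor (Section \ref{sec:wm}). A failure there is shown to produce a bundle of compact abelian groups. The route to these groups, through a sated extension, a square array of iterated limits and a commuting family of unitaries, is the one taken in the solution of Rokhlin's multiple mixing problem \cite{Ope26}, which is the closest earlier work in method; see also \cite{JR08}. Sated extensions are due to Austin \cite{Aus15}. We use no result of \cite{Ope26}. Our systems are not mixing, and the bundle lies over an arbitrary base. We show that it is governed by a cocycle with commuting values, and exclude it by commutative algebra in the manner of \cite{Sch95}.

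The second part passes from the distal factor to $\cZ(X)$ (Sections \ref{sec:main} and \ref{sec:gap}). The difficulty is that the limit joining on $\cZ(X)$ is unknown. In place of this knowledge we use a gap principle: small functions of nearly independent variables cannot cancel each other. It yields an equation of Conze--Lesigne type, as in \cite{HK05a}. We then lower the step with the relatively independent self-product used in \cite{GT12,Ric23}.

\subsection{Applications to Combinatorics}

By Furstenberg's correspondence principle \cite{Fur77}, Theorem \ref{B} reduces a Szemer\'edi-type theorem along any family with Property (W) to a statement about nilmanifolds.

\begin{Corollary}
Let $a_1,\ldots,a_k$ satisfy Property (W), and suppose that statement (ii) of Theorem \ref{B} holds for ergodic nilsystems. Let $E\subset\N$ have positive upper density. Then the set of $n$ for which $E$ contains a configuration $\{x,x+\fl{a_1(n)},\ldots,x+\fl{a_k(n)}\}$ has positive lower density.
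\end{Corollary}

\section{Preliminaries}

Systems are not assumed to be ergodic. Every transformation is denoted by $T$, and $\cI$ is the $\sigma$-algebra of invariant sets. We write $\T=\R/\Z$ and $S^1=e(\T)$.

\subsection{Preliminaries on extensions}

Let $X\to Y$ be an extension with disintegration $(\mu_y)$. It is \emph{weakly mixing} if $\|\E[g\cdot T^hf\mid Y]\|_2\to0$ in density for all bounded $f,g$ with $\E[f\mid Y]=0$. It is \emph{distal} if it is a transfinite tower of compact extensions and inverse limits. We use the following parts of Furstenberg--Zimmer theory \cite{Fur77,Gla03,KL16}.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} There is an intermediate factor $Y^*$, the \emph{distal closure} of $Y$ in $X$, with $X\to Y^*$ weakly mixing and $Y^*\to Y$ distal.
\item\label{E2} Weak mixing over $Y$ passes to intermediate factors and fibre products. It is preserved by pull-back along any extension of $Y$.
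\item\label{E3} A weakly mixing extension and a distal extension of $Y$ are conditionally independent over $Y$ in every joining over $Y$.
\item\label{E4} An ergodic compact extension is a skew product $Y\times_\rho K/L$, and is a factor of an ergodic compact group extension $Y\times_\rho K$. The latter is a compact group extension of each intermediate factor.
\end{enumerate}

A \emph{cocycle} on $Y$ is a measurable map $Y\to S^1$, unless another group is specified. A \emph{coboundary} is a cocycle $TF/F$ with $|F|=1$. An \emph{eigenfunction over $Y$} is a function $w\colon X\to S^1$ such that $Tw/w$ is $Y$-measurable.

\begin{Lemma}[{\cite[Theorem 9.5]{Fur77}}]\label{fur}
Let $X\to Y$ be an extension of ergodic systems, and let $\widehat Y$ be the maximal compact extension of $Y$ in $X$. Let $\lambda'$ be the relatively independent extension to $X^k$ of a joining on $Y^k$. Then every invariant function of $\lambda'$ is $\widehat Y^k$-measurable.
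\end{Lemma}

\begin{Lemma}[{\cite[Lemma C.9]{HK05a}}]\label{descend}
Let a compact connected abelian group $U$ act freely by automorphisms on an ergodic system. Let $\sigma$ be a cocycle such that $(\sigma\circ u)/\sigma$ is a coboundary for all $u\in U$. Then $\sigma$ is the product of a coboundary and a $U$-invariant cocycle.
\end{Lemma}

The next lemma is the abstract form of the construction of sated extensions in \cite{Aus15}.

\begin{Lemma}\label{sate}
Consider a class of objects with a transitive notion of enlargement, in which every sequence of successive enlargements has a limit that enlarges each term. Suppose each object carries countably many \emph{energies}, that is, bounded real functions of its enlargements that do not decrease under further enlargement. Then every object starts a sequence such that no enlargement of the limit increases any energy of any term.
\end{Lemma}

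\begin{proof}
Schedule the energies so that each is visited infinitely often. At step $l$, enlarge the current object so that the current energy is within $1/l$ of its supremum.
\end{proof}

\subsection{Preliminaries on nilfactors}

Put $\Delta_hf=\bar f\cdot T^hf$. A system has \emph{order $r$} if it equals its factor $\cZ_r$. The following facts are in \cite{HK05a,HK18}.
\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} $\hk f_r^{2^r}$ is the iterated Ces\`aro limit of $\int\Delta_{h_1}\cdots\Delta_{h_r}f\,d\mu$. It is the integral of the same quantity over the ergodic components. Also $\hk{f\otimes\bar f}_r\le\hk f_{r+1}^2$.
\item\label{N2} Under an extension $X'\to X$, uniform functions remain uniform and $\cZ(X)\subset\cZ(X')$.
\item\label{N3} An ergodic system $Z$ of order $r$ is an inverse limit of $r$-step nilsystems. It is an extension of $\cZ_{r-1}(Z)$ by a compact abelian group $U$, which is connected if $r\ge2$. The factor $\cZ_1$ is the Kronecker factor.
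\end{enumerate}

\begin{Lemma}\label{lower}
Let $Z$ and $U$ be as in \ref{N3}, with $r\ge2$. Almost every ergodic component $Z^\square$ of $Z\times Z$ is invariant under the diagonal action of $U$, and $Z^\square/U$ has order $r-1$.
\end{Lemma}

\begin{proof}
Almost every component is relatively independent over the Kronecker factors, which gives the invariance. For the rest we may assume that $Z=G/\Gamma$ is a nilsystem with translation $\tau$, and that $U$ is induced by the last term $G_r$ of the lower central series. The orbit of $(x,gx)$ under $(\tau,\tau)$ is conjugate to the orbit of $(x,x)$ under $(\tau,g^{-1}\tau g)$. This element lies in $G\times_{[G,G]}G$, whose quotient by the diagonal copy of $G_r$ is $(r-1)$-step nilpotent \cite[Proposition 7.2]{GT12}.
\end{proof}

\subsection{Preliminaries on limit joinings}

\begin{Definition}
A sequence $(\nu_N)$ of probability measures on $\Z^k$, $k\ge2$, is \emph{admissible} if
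\[
\gamma(\alpha)=\max_{i\ne j}\ \limsup_{N\to\infty}\Big|\int e(\alpha(n_i-n_j))\,d\nu_N(\mathbf n)\Big|
\]
satisfies $\sum_{\alpha\in\T}\gamma(\alpha)^m<\infty$ for some $m\in\N$. A tuple $(f_1,\ldots,f_k)$ of bounded functions is \emph{null} if
$\int\big|\int\prod_iT^{n_i}f_i\,d\mu\big|\,d\nu_N(\mathbf n)\to0$.
\end{Definition}

Given an admissible sequence and a free ultrafilter $\cU$ on $\N$, the \emph{limit joining} $\lambda$ on $X^k$ is defined by
\[
\int f_1\otimes\cdots\otimes f_k\,d\lambda=\lim_{N\to\cU}\iint\prod_iT^{n_i}f_i\,d\mu\,d\nu_N(\mathbf n).
\]
It is compatible with factor maps, and is invariant under the diagonal action of every automorphism of $X$. Define $P_{ij}$ by $\int f(x_i)g(x_j)\,d\lambda=\int P_{ij}f\cdot g\,d\mu$.

\begin{Lemma}\label{basic}
\begin{enumerate}[label=(\roman*)]
\item Let $X$ be ergodic and $i\ne j$. Then $P_{ij}$ vanishes on the orthogonal complement of the Kronecker factor, and multiplies an eigenfunction with eigenvalue $e(\alpha)$ by a number of modulus at most $\gamma(\alpha)$. In particular, $P_{ij}$ is compact and $(P_{ij}^*P_{ij})^m$ is Hilbert--Schmidt.
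\item If $Y$ is a factor of $X$ and $f\perp Y$, then $f(x_i)$ is orthogonal to all $Y^k$-measurable functions.
\item $\lim_{N\to\cU}\int\big|\int\prod_iT^{n_i}f_i\,d\mu\big|^2d\nu_N\le\|\E_\lambda[f_1\otimes\cdots\otimes f_k\mid\cI]\|_2^2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $\gamma$ has countable support and eigenvalues are simple, (i) follows from the spectral theorem and dominated convergence. Part (ii) holds for each $\mathbf n$ before taking the limit. For (iii), bound the inner integral by $\|\frac1H\sum_{h\le H}T^h\prod_iT^{n_i}f_i\|_2$, let $N\to\cU$, and then let $H\to\infty$.
\end{proof}

\section{Reducing Theorems \ref{A} and \ref{B} to Theorem \ref{C}}

Both main theorems follow from a statement about measures on $\Z^k$.

\begin{Main}\label{C}
Let $(\nu_N)$ be admissible. In every system, every tuple that contains a uniform function is null.
\end{Main}

\begin{proof}[Proof that Theorem \ref{C} implies Theorems \ref{A} and \ref{B}]
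Choose $n\le N$ and $t\in[0,1)$ uniformly, and let $\nu_N$ be the law of $(b_0,\ldots,b_k)$, where $b_i=\fl{a_i(n)+t}$. Then $b_0=0$, and $b_i-b_j=\fl{a_i(n)-a_j(n)+s}$ with $s$ uniform in $[0,1)$ and independent of $n$. Poisson summation gives
\[
\int_0^1e(\alpha\fl{x+s})\,ds=\sum_{\xi\in\alpha+\Z}\Big(\frac{\sin\pi\xi}{\pi\xi}\Big)^2e(\xi x).
\]
The weights sum to $1$, so Property (W) and Jensen's inequality show that $(\nu_N)$ is admissible. Since $b_i-\fl{a_i(n)}\in\{0,1\}$, Theorem \ref{A}(i) follows by applying Theorem \ref{C} to the tuples $(T^{-\epsilon_i}f_i)_i$ with $\epsilon_i\in\{0,1\}$.

The square of the supremum in Theorem \ref{A}(ii) is at most the average over $n,n'\le N$ of $|\int\prod_{i\ge1}T^{\fl{a_i(n)}}f_i\cdot T^{\fl{a_i(n')}}\bar f_i\,d\mu|$. The laws of two independent copies of $(b_1,\ldots,b_k)$ form an admissible sequence on $\Z^{2k}$, so the same argument applies.

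For Theorem \ref{B} it suffices to consider ergodic $X$, by dominated convergence in (i) and Fatou's lemma in (ii). By Theorem \ref{A} we may replace each function by its conditional expectation on $\cZ(X)$. Then (i) follows by approximation. For (ii), we have $\E[1_A\mid\cZ(X)]\ge c1_{A'}$ for some $c>0$ and some $A'\in\cZ(X)$ of positive measure. There is a nilsystem factor $Y$ for which $B=\{y:\mu_y(A')>1-\frac1{2k+2}\}$ has positive measure. Now $\mu(\bigcap_{i=0}^kT^{-n_i}A')\ge\frac12\mu(\bigcap_{i=0}^kT^{-n_i}B)$ for all integers $n_i$, and (ii) follows.
\end{proof}

\section{Proof of Theorem \ref{C}}\label{sec:main}

We treat in turn abelian extensions of systems of finite order, relatively independent extensions of the limit joining of $\cZ(X)$, and general systems. We use two results whose proofs, given in Sections \ref{sec:wm} and \ref{sec:gap}, do not depend on this section.

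\begin{Main}\label{D}
Let $(\nu_N)$ be admissible, let $X\to Y$ be weakly mixing, and let $f_1,\ldots,f_k\in L^\infty(X)$. Then
\[
\lim_{N\to\infty}\int\Big\|\E\Big[\prod_iT^{n_i}f_i\Bigm| Y\Big]-\prod_iT^{n_i}\E[f_i\mid Y]\Big\|_2\,d\nu_N(\mathbf n)=0 .
\]
\end{Main}

\begin{Proposition}[Gap principle]\label{gap}
Let $Z$ be ergodic, $\lambda$ a limit joining on $Z^k$, and $\rho_1,\ldots,\rho_k$ cocycles on $Z$. Suppose that some non-zero $\Phi\in L^\infty(\lambda)$ satisfies
\begin{equation}\label{rel}
T\Phi=(\rho_1\otimes\cdots\otimes\rho_k)\,\Phi .
\end{equation}
\begin{enumerate}[label=(\roman*)]
\item Let a compact metrizable group $U$ act continuously on $Z$ by automorphisms. Then for all $u$ near the identity, each $(\rho_i\circ u)/\rho_i$ is a constant times a coboundary.
\item Let $Y_1\subset Y_2\subset\ldots$ be factors that generate $Z$. Then for large $l$ there are $F_{i,l}\colon Z\to S^1$ such that $\rho_i\cdot TF_{i,l}/F_{i,l}$ is $Y_l$-measurable, and $F_{i,l}\to1$ in $L^2$ as $l\to\infty$.
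\end{enumerate}
\end{Proposition}

\subsection{The abelian case}

\begin{Proposition}\label{abelian}
Let $X$ be ergodic, $Z$ a factor of order $r\ge1$, $g_1,\ldots,g_k\in L^\infty(Z)$, and $w_1,\ldots,w_k$ eigenfunctions over $Z$. If $(g_1w_1,\ldots,g_kw_k)$ is not null for some admissible sequence, then every $w_i$ is $\cZ(X)$-measurable.
\end{Proposition}

\begin{proof}
We use induction on $r$. The function $\E[w_i\mid\cZ(X)]/w_i$ is invariant, hence constant. So it suffices to show that $w_i$ is not uniform. By \ref{N1} this follows if
\begin{equation}\label{goal}
w_i\otimes\bar w_i\ \text{ is $\cZ(\eta)$-measurable}
\end{equation}
for a set of ergodic components $\eta$ of $X\times X$ of positive measure.

Put $f_i=g_iw_i$ and $\rho_i=Tw_i/w_i$. By Lemma \ref{basic}(iii), some limit joining has $\E_\lambda[\bigotimes f_i\mid\cI]\neq0$. Each translate of $\bigotimes f_i$ is a $Z^k$-measurable multiple of $\bigotimes w_i$. Hence this conditional expectation equals $\bar\Phi\cdot\bigotimes w_i$ with $\Phi$ a function on $Z^k$, and \eqref{rel} holds. Let $U$ be as in \ref{N3}. By Proposition \ref{gap}(i), for all $i$ and all $u$ in an open subgroup of $U$,
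\begin{equation}\label{CL}
(\rho_i\circ u)/\rho_i\ \text{ is a constant times a coboundary.}
\end{equation}

Let $r=1$, so that $Z=U$. If $\eta$ lies over the graph of a rotation $u$ satisfying \eqref{CL}, then $w_i\otimes\bar w_i$ is an eigenfunction of $\eta$ times a function on $Z$. This proves \eqref{goal}.

Let $r\ge2$. Then $U$ is connected, so \eqref{CL} holds for all $u$. We have
\[
\Big|\int\prod_iT^{n_i}f_i\,d\mu\Big|^2=\int\prod_iT^{n_i}(f_i\otimes\bar f_i)\,d(\mu\times\mu).
\]
By dominated convergence, $(f_i\otimes\bar f_i)_i$ is not null on a set of components $\eta$ of positive measure. Fix a typical such $\eta$. Let $Z^\square$ be its image in $Z\times Z$, and let $Z'=Z^\square/U$, which has order $r-1$ by Lemma \ref{lower}.

For the cocycle $\rho_i\otimes\bar\rho_i$ on $Z^\square$ the constants in \eqref{CL} cancel. By Lemma \ref{descend}, $w_i\otimes\bar w_i=G_iw_i'$, where $G_i\colon Z^\square\to S^1$ and $w_i'$ is an eigenfunction over $Z'$. Since $Z^\square\to Z'$ is an abelian group extension, $L^2(Z^\square)$ is spanned by products $g'\zeta$, with $g'\in L^\infty(Z')$ and $\zeta\colon Z^\square\to S^1$ an eigenfunction over $Z'$. Approximate the functions $(g_i\otimes\bar g_i)G_i$ by sums of such products, one index at a time. This gives a tuple $(g_i'\zeta_iw_i')_i$ that is not null. By induction $\zeta_iw_i'$ is $\cZ(\eta)$-measurable. So are $\zeta_i$ and $G_i$, by \ref{N2}. This proves \eqref{goal}.
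\end{proof}

\subsection{The relatively independent case}

\begin{Proposition}\label{relerg}
Let $X$ be ergodic and $Z=\cZ(X)$. Let $\lambda_Z$ be a limit joining on $Z^k$, and $\lambda'$ its relatively independent extension to $X^k$. Then every invariant function of $\lambda'$ is $Z^k$-measurable.
\end{Proposition}

\begin{proof}
We must show that $\E_{\lambda'}[\bigotimes f_i\mid\cI]=0$ if some $f_i$ is uniform. By Lemma \ref{fur} we may assume that $X\to Z$ is compact. Let $X'$ be a group extension as in \ref{E4}. By \ref{N2}, $\E[f\mid\cZ(X')]=\E[f\mid Z]$ for $f\in L^\infty(X)$. So the measure $\lambda'$ formed from $X'$ projects to the one formed from $X$. We may therefore assume that $X=Z\times_\rho K$ with $K$ a compact group, and still $Z=\cZ(X)$.

Over each ergodic component of $\lambda_Z$, the cocycle $(\rho(z_1),\ldots,\rho(z_k))$ has a Mackey group, a closed subgroup of $K^k$. The extension over that component is ergodic exactly when this group is $K^k$. Suppose the proposition fails. Choose a minimal $I\subset\{1,\ldots,k\}$ such that, with positive probability, the projection $M$ of the Mackey group to $K^I$ is proper.

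\claim{1}{$|I|\ge3$.}

\noindent Assume this for now. Almost surely $M$ projects onto every proper subproduct of $K^I$. Given distinct $i,j,j'\in I$, it thus contains elements with arbitrary $i$-th coordinate supported on $\{i,j\}$, and others supported on $\{i,j'\}$. Their commutators show that $M\supset[K,K]^I$. So when $M$ is proper, it is annihilated by a non-trivial character of $K^I$.

There are countably many characters. Hence we find characters $\chi_1,\ldots,\chi_k$ of $K$, say with $\chi_1\ne1$, and a non-zero $\Phi$ satisfying \eqref{rel} for $\rho_i=\chi_i\circ\rho$. View $\chi_i$ as a function on $X$. Then $\chi_1\perp Z$, and $\bar\Phi\cdot\bigotimes\chi_i$ is a non-zero invariant function of the limit joining $\lambda$ on $X^k$.

Apply Proposition \ref{gap}(ii) with $Y_l=\cZ_l(X)$. The functions $w_i=\chi_iF_{i,l}$ are eigenfunctions over $Y_l$, and $\E[\bar\Phi\mid Y_l^k]\cdot\bigotimes w_i\to\bar\Phi\cdot\bigotimes\chi_i$. So for large $l$ there are $g_i\in L^\infty(Y_l)$ such that $f_i=g_iw_i$ satisfy $\E_\lambda[\bigotimes f_i\mid\cI]\ne0$. This means that
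\[
\lim_{H\to\infty}\lim_{N\to\cU}\frac1H\sum_{h\le H}\iint\prod_iT^{n_i}\bar f_i\cdot T^{n_i+h}f_i\,d\mu\,d\nu_N>0 .
\]
Consider the law of $(n_1,\ldots,n_k,n_1+h,\ldots,n_k+h)$, where $h\le H$ is uniform and $\mathbf n$ has law $\nu_{N(H)}$. For suitable $N(H)\to\infty$, these laws form an admissible sequence for which $(\bar f_1,\ldots,\bar f_k,f_1,\ldots,f_k)$ is not null. By Proposition \ref{abelian}, $w_1$ is $Z$-measurable. This is impossible for large $l$, because $w_1\to\chi_1$.

\smallskip\noindent\emph{Proof of Claim 1.} Suppose $|I|\le2$. Then there are $i\ne j$, a uniform $f$, a bounded $g$ and a bounded $Z^k$-measurable $G$ such that $f(x_i)g(x_j)G$ is not orthogonal to $\cI$ under $\lambda'$. By \ref{N2}, $f(x_i)g(x_j)$ is then not uniform.

On the other hand, by Lemma \ref{basic}(i), $\lambda'$ and $\lambda$ have the same pair marginals, and $\|P_{ij}\varphi\|_2\le\epsilon+C_\epsilon\hk\varphi_2$ for all $\epsilon>0$ and $|\varphi|\le1$. By \ref{N1}, $\hk{f(x_i)g(x_j)}_r^{2^r}$ is the iterated mean of $\int P_{ij}(\Delta_{h_1}\cdots\Delta_{h_r}f)\cdot\Delta_{h_1}\cdots\Delta_{h_r}g\,d\mu$. It vanishes for every $r$, because the iterated mean of $\hk{\Delta_{h_1}\cdots\Delta_{h_r}f}_2^4$ is $\hk f_{r+2}^{2^{r+2}}=0$. This is a contradiction.
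\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{C}]
By \ref{N1} and dominated convergence we may assume that $X$ is ergodic. By Theorem \ref{D} and \ref{E1} we may assume that $X$ is distal over $Z=\cZ(X)$. Let $\lambda$ be any limit joining on $X^k$, and let $\lambda'$ be as in Proposition \ref{relerg}. In view of that proposition and Lemma \ref{basic}(iii), it suffices to show that $\lambda=\lambda'$.

We climb the tower from $Z$ to $X$, using Furstenberg's unique ergodicity argument. Limit stages are immediate. Suppose that $\lambda=\lambda'$ on $Y^k$, and that the next stage is $Y\times_\rho K/L$. Let $f_i(y,v)=g_i(y)\varphi_i(v)$, with $g_i$ bounded, $\varphi_i\in C(K/L)$, and some $\varphi_i$ of mean zero. By Proposition \ref{relerg} the Birkhoff averages of $\bigotimes f_i$ tend to $0$ almost everywhere for $\lambda'$. They are equicontinuous on each fibre $(K/L)^k$, and the fibre measures of $\lambda'$ have full support. So they tend to $0$ at every point of almost every fibre, and hence almost everywhere for $\lambda$. Thus $\int\bigotimes f_i\,d\lambda=0$, and $\lambda=\lambda'$ at the next stage.
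\end{proof}

\section{Proof of Theorem \ref{D}}\label{sec:wm}

We use induction on $k$. Let $k=2$ and $\E[f_1\mid Y]=0$. The sequence $\|\E[T^hf_1\cdot f_2\mid Y]\|_2^2$ is a correlation sequence of $X\times_YX$ that tends to $0$ in density. It is therefore the Fourier transform of a continuous complex measure. Since $\gamma$ has countable support, the theorem follows by dominated convergence. From now on $k\ge3$, and the theorem is known for $k-1$.

Fix a free ultrafilter $\cU$. Given an extension $X\to Y$, choose compact metric models. Let $\lambda_{\mathbf n,y}$ be the image of $\mu_y$ under $x\mapsto(T^{n_i}x)_i$. Let $\P$ be the $\cU$-limit of the laws of $((T^{n_i}y)_i,\lambda_{\mathbf n,y})$ under $\nu_N\times\mu$. This is an invariant measure on $\Omega=Y^k\times\operatorname{Prob}(X^k)$. We call $(\Omega,\P)$ the \emph{limit system}, and write
\[
\omega=(y_1,\ldots,y_k,\lambda_\omega),\qquad\Lambda_\omega(f_1,\ldots,f_k)=\int f_1\otimes\cdots\otimes f_k\,d\lambda_\omega .
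\]
Each $T^{n_i}x$ has law $\mu$, so $L^1$-approximation by continuous functions gives the following. For any finite list of tuples of bounded measurable functions,
\begin{equation}\label{law}
\E\Big[\prod_iT^{n_i}f_i\Bigm|Y\Big]\ \longrightarrow\ \Lambda_\omega(f_1,\ldots,f_k)\qquad\text{jointly in law, along }\cU .
\end{equation}
In particular the models play no role, and $\lambda_\omega$ has marginals $\mu_{y_i}$. If $X\to Y$ is weakly mixing, then by induction any $k-1$ coordinates are independent under $\lambda_\omega$. We must show that $\lambda_\omega$ is a product measure, for every $\cU$.

\subsection{The algebraic case}

A \emph{module} over $Y$ is a Borel bundle $A=(A_y)$ of countable abelian groups, with isomorphisms $T\colon A_y\to A_{Ty}$. We give $A$ the counting measure on fibres, integrated over $Y$. For a section $\chi$, put $(T^h\chi)(y)=T^{-h}(\chi(T^hy))$. The dual groups with their Haar measures form an extension $\widehat A\to Y$. Sections are functions on $\widehat A$, and $\E[\chi\mid Y]=1_{\{\chi=0\}}$.

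We call $A$ \emph{weakly mixing} if $\widehat A\to Y$ is, that is, if
\begin{equation}\label{wm}
\mu\{T^h\chi=\chi'\ne0\}\to0\ \text{ in density, for all sections }\chi,\chi' .
\end{equation}
The union of the invariant subsets of $A$ with finite fibres is a submodule $A^c$. By the mean ergodic theorem in $L^2(A\setminus0)$, \eqref{wm} is equivalent to $A^c=0$. We call $A$ \emph{distal} if it is exhausted by a transfinite chain of submodules whose successive quotients $Q$ satisfy $Q=Q^c$.

Both properties pass to submodules and pull-backs, and distality passes to quotients. A module with both properties is zero. Hence every homomorphism from a distal module to a weakly mixing module vanishes. Iterating $A\mapsto A/A^c$ shows that each module has a unique distal submodule with weakly mixing quotient, its \emph{distal part}.

\begin{Proposition}\label{alg}
Theorem \ref{D} holds for $\widehat A\to Y$ whenever $A$ is a weakly mixing module.
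\end{Proposition}

\begin{proof}
Suppose not. Condition \eqref{wm} passes to almost every ergodic component, so by dominated convergence we may assume that $Y$ is ergodic. After pulling back to an ergodic extension, we may assume that $e(\alpha)$ is an eigenvalue of $Y$ whenever $\gamma(\alpha)>0$.

By \eqref{law}, $\Lambda_\omega$ takes only the values $0$ and $1$ on $\prod_iA_{y_i}$. The set $R_\omega$ where it equals $1$ is a subgroup. It is the limit in law of the group of relations $\sum_iT^{-n_i}v_i=0$, $v_i\in A_{T^{n_i}y}$. Choose $\cU$ such that $R_\omega\ne0$ with positive probability. By the induction hypothesis, an element of $R_\omega$ with a zero coordinate is zero.

For $i\ne j$ let $R^{ij}$ be the projection of $R$ to $A_{y_i}\oplus A_{y_j}$, a module over $\Omega$. Let $G^{ij}$ be the preimage of the distal part of $(A_{y_i}\oplus A_{y_j})/R^{ij}$. The two axes are weakly mixing and meet $R^{ij}$ trivially. So they meet $G^{ij}$ trivially, and $G^{ij}_\omega$ is the graph of an isomorphism between subgroups of $A_{y_i}$ and $A_{y_j}$. For $(i,j)=(1,2)$ we call this isomorphism $\phi_\omega$.

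An \emph{enlargement} of $(Y,A)$ is an ergodic extension $\tilde Y\to Y$, together with a weakly mixing module $\tilde A$ over $\tilde Y$ that contains the pull-back of $A$. Its limit system extends $\Omega$, and $G^{ij}\subset\tilde G^{ij}$. Apply Lemma \ref{sate} to the energies
\[
\tilde\P\big(\chi(y_i)\in\dom\tilde G^{ij}\big)\qquad\text{and}\qquad\big\|\E[F(\omega)\mid\tilde y_i,\tilde y_j]\big\|_2 .
\]
Here $\chi$ runs through countably many sections that exhaust $A$, and $F$ runs through a countable dense subset of $L^2(\Omega)$. We may then assume that, for every enlargement and all $i\ne j$, almost surely:
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} if $(v,w)\in\tilde G^{ij}$, then $v\in A$ if and only if $w\in A$;
\item\label{S2} given $\omega$, the pair $(\tilde y_i,\tilde y_j)$ has law $\tilde\mu_{y_i}\times\tilde\mu_{y_j}$, where $(\tilde\mu_y)$ disintegrates $\tilde Y\to Y$.
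\end{enumerate}
For \ref{S1} we used that $G^{ij}\subset\tilde G^{ij}$ are graphs. For \ref{S2} we used Lemma \ref{basic}(i), by which $\tilde\mu_{y_i}\times\tilde\mu_{y_j}$ is the law of the pair given $(y_i,y_j)$. We make three claims.

\claim{1}{There are a submodule $A^0\subset A$ and an invariant set $\Omega_0$ of positive measure such that $\phi_\omega$ restricts to an isomorphism $A^0_{y_1}\to A^0_{y_2}$ for $\omega\in\Omega_0$. An element of $R_\omega$ with one coordinate in $A^0$ has all its coordinates in $A^0$, and a non-zero such element exists with positive probability.}

\claim{2}{Let $\tilde Y\to Y$ be an ergodic extension and $u$ an endomorphism of the pull-back of $A^0$. Then $u_{\tilde y}$ depends only on $y$, and $u_{y_2}\phi_\omega=\phi_\omega u_{y_1}$ on $\Omega_0$.}

\claim{3}{There are a countable abelian group $M$, an abelian group $\cG$ of automorphisms of $M$, and an identification $A^0=Y\times M$ under which $T^h(y,v)=(T^hy,\alpha_h(y)v)$ with $\alpha_h(y)\in\cG$. Moreover, there are a system $\Pi$ with two independent factor maps $y,y'$ onto $Y$, and a measurable map $\psi\colon\Pi\to\cG$, such that $\alpha_h(y')\alpha_h(y)^{-1}=\psi(T^h\pi)\psi(\pi)^{-1}$.}

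We first derive a contradiction from the claims. By Claim 1 and \eqref{law}, there are non-zero $v_1,\ldots,v_k\in M$ such that $\sum_i\alpha_{n_i}(y)^{-1}v_i=0$ with limiting probability $\delta>0$. Replace $M$ by the subgroup generated by the $\cG$-orbits of the $v_i$, and $\cG$ by its restriction to that subgroup. An element of $\cG$ is now determined by its values at the $v_i$, so $\cG$ is countable.

Let $\epsilon=\delta/(3k)$. By Claim 3 there is a finite symmetric set $S\subset\cG$ such that, for every $h$, $\alpha_h(y')\alpha_h(y)^{-1}\in S$ with probability above $1-\epsilon$. By independence there are $g_h\in\cG$ with
\begin{equation}\label{tight}
\mu\{y:\alpha_h(y)\in g_hS\}>1-\epsilon .
\end{equation}
The cocycle identity gives $g_{h+h'}g_h^{-1}g_{h'}^{-1}\in S^3$. So all $g_h$ lie in the finitely generated group $\cG_1=\langle g_1,S\rangle$, and $g_h=h\theta+O(1)$ in $\cG_1\otimes\R$ for some $\theta$. By \eqref{tight} there are also $w_i\in Sv_i$ such that
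\begin{equation}\label{unit}
\sum_ig_{n_i}^{-1}w_i=0
\end{equation}
for a set of $\mathbf n$ of positive limiting measure.

The ring $\mathcal O=\Z[\cG_1]$ is Noetherian. Multiplying the tuple $(w_i)$ by an element of $\mathcal O$, we may assume that its annihilator is a prime ideal $\mathfrak p$. Then $\mathfrak p$ is the annihilator of one coordinate, say $w_1$. Let $\mathbb K$ be the fraction field of $\mathcal O/\mathfrak p$, and write $g\mapsto\bar g$ for the map $\cG_1\to\mathbb K^\times$. There is an $\mathcal O$-linear map $\sum_i\mathcal Ow_i\to\mathbb K$ that does not vanish at $w_1$. It turns \eqref{unit} into $\sum_ic_i\bar g_{n_i}^{-1}=0$ with $c_1\neq0$.

For an absolute value on $\mathbb K$ we have $\log|\bar g_h|=h\ell(\theta)+O(1)$, where $\ell$ is the linear extension of $g\mapsto\log|\bar g|$. Two non-zero terms of a vanishing sum have comparable size. So if $\ell(\theta)\ne0$, then \eqref{unit} forces $n_i-n_j=O(1)$ for some $i\ne j$. This event has limiting measure zero, by Fourier inversion and admissibility. Hence $\ell(\theta)=0$ for every absolute value.

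It follows that the image of $\theta$ in $\bar\cG_1\otimes\R$ is zero. Indeed, discrete valuations are integer-valued, so this image lies in $\Gamma\otimes\R$, where $\Gamma\subset\bar\cG_1$ is their common kernel. As $\mathbb K$ is finitely generated, $\Gamma$ is algebraic over the prime field. In positive characteristic $\Gamma$ is finite. In characteristic zero it lies in a number field, whose absolute values extend to $\mathbb K$, and these separate the points of $\Gamma\otimes\R$ by Dirichlet's unit theorem.

Thus $\bar g_h$ takes finitely many values, and so does $g_hw_1$. By \eqref{tight}, for every $h$ the element $\alpha_h(y)w_1$ lies in a fixed finite subset of $M\setminus0$ with probability above $1/2$. This contradicts \eqref{wm}. It remains to prove the claims.

\smallskip\noindent\emph{Proof of Claim 1.} Call $E\subset A$ \emph{stable} if, almost surely, $1_E(v)=1_E(w)$ for all $(v,w)\in G^{ij}_\omega$ and all $i\neq j$. The stable sets form a $\sigma$-algebra. Let $(\P_e)$ be the ergodic decomposition of $\P$. For $v\in A_y$ put
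\[
p_e(v)=\P_e(v\in\dom\phi_\omega\mid y_1=y),\qquad D_e=\{p_e=1\}.
\]
For almost every $e$, the module $(A_{y_1}\oplus A_{y_2})/G^{12}$ over $\tilde Y=(\Omega,\P_e)$ is an enlargement in two ways. An element of the first copy of $A$ lies in the second copy exactly when it lies in $\dom\phi$.

Form the limit system of this enlargement, and let $\omega'\in\Omega$ be the point induced by the first copy. Let $(v,w)\in G^{ij}_{\omega'}$. By \ref{S1} for the second copy, the events $v\in\dom\phi_{\tilde y_i}$ and $w\in\dom\phi_{\tilde y_j}$ coincide. By \ref{S2} for the first copy, they are independent given $\omega'$, with probabilities $p_e(v)$ and $p_e(w)$. Hence
\begin{equation}\label{01}
p_e(v)=p_e(w)\in\{0,1\}.
\end{equation}
So $D_e$ is a stable submodule. The same holds for the submodule $D_e'$ defined from the range of $\phi$.

Choose sections such that $\Omega_1=\{0\ne(\chi_i(y_i))_i\in R_\omega\}$ has probability $\delta>0$. Consider the measure $E\mapsto\P(\Omega_1\cap\{\chi_1(y_1)\in E\})$ on stable sets. It has an atom. Otherwise, for each $q$, we could split $A$ into $q$ stable sets of mass $\delta/q$. For one of them, $V=\{\chi_1\in E\}$ and $V'=\{\chi_2\in E\}$ both have measure at most $2/q$. Stability gives $\langle P_{12}\sqrt q\,1_V,\sqrt q\,1_{V'}\rangle\ge\delta$. Since $\sqrt q\,1_V\to0$ weakly, this contradicts the compactness of $P_{12}$.

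Shrink $\Omega_1$ to correspond to an atom, and let $V_1=\{y:\P(\Omega_1\mid y_1=y)>0\}$. By \eqref{01}, for almost every $e$ the function $p_e\circ\chi_1$ is either $0$ almost everywhere on $V_1$, or $1$ almost everywhere on $V_1$. On $\Omega_1$ we have $y_1\in V_1$ and $\chi_1(y_1)\in\dom\phi_\omega$. So the second alternative holds for almost every $e$ with $\P_e(\Omega_1)>0$. The same argument applies to $D_e'$ and $\chi_2$.

Let $\Omega_0$ be the union of these components. Let $A^0$ consist of the elements that lie in $D_e\cap D'_e$ for almost all of them. By Fubini's theorem, $A^0$ is a stable submodule, it contains $\chi_i(y_i)$ on $\Omega_1$, and it lies in the domain and the range of $\phi_\omega$ on $\Omega_0$. Stability gives the remaining assertions.

\smallskip\noindent\emph{Proof of Claim 2.} The map $(u_{\tilde y_i})_i$ preserves $R_\omega\cap\prod_iA^0_{y_i}$, since $u$ preserves relations for each $\mathbf n$. Hence, over $\Omega_0$, the homomorphism $u_{\tilde y_2}\phi_\omega-\phi_\omega u_{\tilde y_1}$ vanishes on $A^0_{y_1}\cap\dom R^{12}$. The quotient of $A^0_{y_1}$ by this submodule embeds in $G^{12}/R^{12}$, so it is distal. The target is weakly mixing. Therefore $u_{\tilde y_2}=\phi_\omega u_{\tilde y_1}\phi_\omega^{-1}$. By \ref{S2} the two sides are independent given $\omega$, so they do not depend on the lifts $\tilde y_1,\tilde y_2$. Since $Y$ is ergodic, $y_1$ still has law $\mu$ on $\Omega_0$. The claim follows.

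\smallskip\noindent\emph{Proof of Claim 3.} Start at a random $y\in Y$. Choose $\omega\in\Omega_0$ conditioned on $y_1=y$, and move to $y_2$. Choose a new $\omega\in\Omega_0$ conditioned on that value of $y_2$, and move to its $y_1$. Do this $m$ times. The joint law of the two endpoints is dominated by a multiple of the joining with operator $(P_{12}^*P_{12})^m$. By Lemma \ref{basic}(i) it is absolutely continuous with respect to $\mu\times\mu$.

Finally apply $T^h$ to the endpoint, with $h$ independent and of full support in $\Z$. The joint density of the endpoints is now positive almost everywhere, by ergodicity, and it is invariant. Reweight by its reciprocal. We obtain a system $\Pi$ of paths $\pi$ with independent endpoints $y,y'$. Composing the maps $\phi_\omega^{\pm1}$ and $T^h$ gives equivariant isomorphisms $\psi_\pi\colon A^0_y\to A^0_{y'}$. By Claim 2 they commute almost surely with any given endomorphism of $A^0$.

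Let $y_0,y,y'$ be independent. Choosing paths independently given their endpoints, form three kinds of loops based at $y_0$:
\begin{enumerate}[label=(\alph*)]
\item two paths from $y_0$ to $y$;
\item paths from $y_0$ to $y$ and from $y_0$ to $Ty$, joined by $T$;
\item paths from $y_0$ to $y$, from $y$ to $y'$, and from $y_0$ to $y'$.
\end{enumerate}
Each space of loops is an extension of $Y$, and going round the loop is an automorphism of the pull-back of $A^0$. By Claim 2, on almost every ergodic component this automorphism comes from an automorphism of $A^0$. The latter commutes with a countable set of endomorphisms that is dense for convergence in measure on sections. So it is central.

Take a countable dense subgroup of the group of central automorphisms of $A^0$. For typical $y_0$, put $M=A^0_{y_0}$, and let $\cG$ be the closure in $\operatorname{Aut}(M)$ of the restrictions of that subgroup. Then $\cG$ is abelian, and contains the automorphism defined by almost every loop. By (a), almost all paths from $y_0$ to $y$ give isomorphisms $M\to A^0_y$ in a single $\cG$-coset. Use a measurable choice from this coset to identify $A^0_y$ with $M$. By (b) the cocycle $\alpha_h$ takes values in $\cG$, and by (c) so does $\psi$. The identity in Claim 3 expresses the equivariance of $\psi$.
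\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{D}]
Suppose that $X\to Y$ is weakly mixing and that, with positive probability, $\lambda_\omega$ is not a product measure. We construct a module that violates Proposition \ref{alg}.

An \emph{enlargement} now means a weakly mixing extension $\tilde X\to\tilde Y$, with compatible factor maps onto $X$ and $Y$ that send $\tilde\mu_{\tilde y}$ to $\mu_y$. Its limit system extends $\Omega$, and $\lambda_{\tilde\omega}$ projects to $\lambda_\omega$. Inverse limits of enlargements are enlargements. Apply Lemma \ref{sate} to the energies
\[
\int\big\|\E_{\lambda_{\tilde\omega}}[f(x_i)\mid\tilde x_j,\ j\ne i]\big\|_2^2\,d\tilde\P(\tilde\omega),
\]
with $f$ in a countable dense subset of $L^2(X)$. We may then assume that, in every enlargement, these conditional expectations depend only on $(x_j)_{j\ne i}$. The $\tilde x_j$ with $j\ne i$ are independent. It follows that
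\begin{equation}\label{ideal}
\Lambda_{\tilde\omega}(f_1,\ldots,f_k)=\Lambda_\omega(f_1^\flat,\ldots,f_k^\flat)\quad\text{whenever some $f_i$ is a function of $x_i$,}
\end{equation}
where $f_j^\flat$ is the conditional expectation of $f_j$ given $x_j$ under $\tilde\mu_{\tilde y_j}$.

\smallskip\noindent\emph{A double enlargement.} Let $W=\Omega\times X^k$, with the invariant measure $\int\delta_\omega\times\lambda_\omega\,d\P$. Let $B$ be the distal closure of $\Omega$ in $W$. Let $S$ be the distal closure of the factor generated by $B$ and $x_3,\ldots,x_k$. Then $W\to S$ and $S\to B$ are weakly mixing. Write $x,x',y,y'$ for the coordinates $x_1,x_2,y_1,y_2$ of $W$.

By \ref{E2} and \ref{E3}, any $k-1$ of the $x_i$ remain independent given $b\in B$, with laws $\mu_{y_i}$. By \ref{E3} again, given $s\in S$ the points $x$ and $x'$ have laws $\mu_y$ and $\mu_{y'}$. So $W\to S$ is an enlargement in two ways, through $x$ and through $x'$. Let
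\[
M_s\colon L^2(\mu_y)\to L^2(\mu_{y'}),\qquad M_sf=\E[f(x)\mid s,x'].
\]

Now form the limit system of $W\to S$. A point of it gives $s_1,\ldots,s_k\in S$, lying over $b_1,\ldots,b_k\in B$. It also gives two forms $\Lambda$ and $\Lambda'$, one from each enlargement. Let $I$ be a non-empty proper set of indices. Put functions $g_i$ of $x'$ in the positions $i\in I$, and functions $f_j$ of $x$ in the others. Applying \eqref{ideal} to both enlargements gives
\begin{equation}\label{star}
\Lambda\big((M_{s_i}^*g_i)_{i\in I},(f_j)_{j\notin I}\big)=\Lambda'\big((g_i)_{i\in I},(M_{s_j}f_j)_{j\notin I}\big).
\end{equation}

From now on restrict all forms to functions of mean zero. Since any $k-1$ coordinates are independent, fixing one argument of such a form leaves an $L^2$ kernel in the others. So the forms are bounded on the $L^2$ spaces, and fixing all but two arguments leaves a Hilbert--Schmidt form. Let $N_i(\Lambda)$ be the orthogonal complement of the space of vectors that make $\Lambda$ vanish identically when placed in position $i$.

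\claim{1}{Given $(b_1,\ldots,b_k,\Lambda,\Lambda')$, any $k-1$ of the $s_i$ are independent, and $s_i$ has its conditional law given $b_i$.}

\claim{2}{With positive probability, $M_{s_1}$ does not vanish on $N_1(\Lambda)$.}

Assume both claims. For $b\in B$, call a unit vector $f\in L^2(\mu_y)$ \emph{pure} if there is a unit vector $g$ such that $M_sf=c(s)g$, with $|c(s)|=1$, for almost every $s$ over $b$. By \eqref{star}, the claims and Lemma \ref{linalg} in the appendix,
\begin{equation}\label{found}
\text{with positive probability, $\Lambda(f_1,\ldots,f_k)\ne0$ for some pure $f_i$ of mean zero.}
\end{equation}

A conditional expectation preserves the norm only of the functions it fixes. So $f$ is pure exactly when $f(x)=c(s)g(x')$ almost surely given $b$. As $x$ and $x'$ are independent given $b$, this forces $|f|=|g|=1$. Hence the pure vectors form a group under multiplication. Moreover $\int f=c(s)\int g$. If $\int f\ne0$, then $c$ is constant, and by independence so is $f$. Thus pure vectors are proportional or orthogonal, and modulo constants they form a countable abelian group $A_b$.

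Purity is the Borel condition $\iint|\langle M_sf,M_{s'}f\rangle|^2=1$, with both integrals taken over the fibre of $b$. By the Lusin--Novikov theorem, $A=(A_b)$ is a module over $B$, exhausted by countably many sections $\chi$ with measurable representatives $w_\chi(b,x)\in S^1$. By orthogonality,
\[
\Big|\E\Big[\prod_iT^{n_i}w_{\chi_i}\Bigm|B\Big]\Big|=1_{\{\sum_iT^{n_i}\chi_i=0\}} .
\]
The same identity for two factors shows that $A$ is weakly mixing, because $W\to B$ is. By \eqref{found} and \eqref{law}, there are sections for which $\sum_iT^{n_i}\chi_i=0$ and $T^{n_1}\chi_1\ne0$ with positive limiting probability. This contradicts Proposition \ref{alg}.

\smallskip\noindent\emph{Proof of Claim 1.} Before passing to the limit in \eqref{law}, the conditioning variables are functions of $(\mathbf n,b)$. Test against bounded continuous functions of finitely many of them, and apply the induction hypothesis to the weakly mixing extension $S\to B$.

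\smallskip\noindent\emph{Proof of Claim 2.} Write $\Lambda=\Lambda_{\omega'}$ with $\omega'\in\Omega$. The points $\omega'$ and $s_1$ lie over a common point $y$, the first coordinate of $\omega'$. They are independent given $y$, because before the limit $\omega'$ is a function of $\mathbf n$ and that point.

Suppose the claim fails. Then for almost every pair $\omega,\omega'$, chosen independently over the same first coordinate $y$, we have $M_sN_1(\Lambda_{\omega'})=0$ for almost every $s$ over $\omega$. Now
\[
\Lambda_\omega(f_1,\ldots,f_k)=\E\big[(M_sf_1)(x_2)f_2(x_2)\cdots f_k(x_k)\mid\omega\big].
\]
Hence $N_1(\Lambda_{\omega'})\perp N_1(\Lambda_\omega)$. If $Q_\omega$ is the projection onto $N_1(\Lambda_\omega)$, this gives $\E[Q_\omega\mid y]^2=0$, and so $Q_\omega=0$ almost surely. Thus $\Lambda_\omega$ vanishes on functions of mean zero, and $\lambda_\omega$ is a product measure. This is contrary to our assumption.
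\end{proof}

\section{A gap principle for cocycles}\label{sec:gap}

The idea is that the iterates of the cocycle move by small steps, and cannot be at an intermediate distance from the functions on the smaller factor.

\begin{proof}[Proof of Proposition \ref{gap}]
As $|\Phi|$ is invariant, we may assume that $|\Phi|=1_E$ for an invariant set $E$. We prove both parts together, suppressing some of the dependence on $l$.

In (i), take any sequence $u_l$ tending to the identity, let $Y_l$ be trivial, and put
\[
\sigma_i=(\rho_i\circ u_l)/\rho_i,\qquad\Psi=(\Phi\circ u_l)\bar\Phi,\qquad E_l=E,\qquad\Theta=1 .
\]
Here $U$ acts diagonally on $Z^k$, preserving $\lambda$. In (ii), put $\sigma_i=\rho_i$, $\Psi=\Phi$ and $E_l=\{\E[1_E\mid Y_l^k]>1/2\}$, and let $\Theta$ be the phase of $\E[\Phi\mid Y_l^k]$.

For $V\colon Z\to S^1$, let $d(V)$ be the $L^2$-distance from $V$ to the $S^1$-valued functions on $Y_l$. Then $d(TV)=d(V)$ and $d(VV')\le d(V)+d(V')$. In both cases $E_l$ is invariant, $\lambda(E_l\triangle E)\to0$, and there are positive $\epsilon_l\to0$ with
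\begin{equation}\label{setup}
T\Psi=\Big(\bigotimes\sigma_i\Big)\Psi,\qquad\|\Psi-\Theta1_{E_l}\|_2\le\epsilon_l,\qquad d(\sigma_i)\le\epsilon_l .
\end{equation}
By ergodicity, each $z_i$ is independent of $E_l$. Moreover,
\begin{equation}\label{orth}
\text{if $v\perp Y_l$, then $v(z_i)$ is orthogonal in $L^2(E_l)$ to all $Y_l^k$-measurable functions.}
\end{equation}
In case (i) this is the independence just noted, and in case (ii) it is Lemma \ref{basic}(ii). Put $\sigma_i^{(h)}=\sigma_i\cdot T\sigma_i\cdots T^{h-1}\sigma_i$.

\claim{1}{For large $l$ we have $d(\sigma_i^{(h)})<\sqrt{\epsilon_l}$ for all $i$ and all $h\in\N$.}

\noindent Assume the claim, and drop the index $i$. By the mean ergodic theorem, the Ces\`aro averages of $\sigma^{(h)}(z)\overline{\sigma^{(h)}(z')}$ converge in $L^2(Z\times_{Y_l}Z)$ to a kernel $K$. It satisfies $K=(\sigma\otimes\bar\sigma)\,TK$ and $\|K-1\|_2\le2\sqrt{\epsilon_l}$.

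On the fibre over $y$, $K$ defines a positive operator $K_y$ of trace at most $1$. The unitary $f\mapsto\sigma\cdot Tf$ conjugates $K_{Ty}$ to $K_y$. So the top eigenvalue of $K_y$ is constant in $y$. It is at least $\int K=1-o(1)$, and hence it is simple. Choose unit eigenvectors with non-negative fibre integrals, measurably in $y$. They form a function $F$ with $\|F-1\|_2=o(1)$ and $\sigma\cdot TF=\sigma'F$, where $\sigma'\colon Y_l\to S^1$. Then $|F|$ is invariant, so $|F|=1$. This proves (ii). Since $(u_l)$ was arbitrary, it also proves (i).

\smallskip\noindent\emph{Proof of Claim 1.} Suppose it fails for infinitely many $l$. For these $l$, take the first $h$ for which $\delta=\max_id(\sigma_i^{(h)})\ge\sqrt{\epsilon_l}$.Then $\delta\le\sqrt{\epsilon_l}+\epsilon_l$, so $\delta\to0$ and $\epsilon_l/\delta\to0$. Write $\sigma_i^{(h)}=F_i(1+\delta v_i)$, where $F_i$ is the phase of $\E[\sigma_i^{(h)}\mid Y_l]$. Then $\max_i\|v_i\|_2=1$ and $|\delta v_i|\le2$.

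Put $v_i'=v_i-\E[v_i\mid Y_l]$ and $r=|\E[\sigma_i^{(h)}\mid Y_l]|$. The conditional second moments of $\delta v_i$ and $\delta v'_i$ are $2(1-r)$ and $1-r^2$. Hence $\frac12\|v_i\|_2^2\le\|v_i'\|_2^2\le1$.

We have $v_i'\to0$ weakly. In case (ii) this holds because $v_i'\perp Y_l$. In case (i),
\[
\|T\sigma_i^{(h)}-\sigma_i^{(h)}\|_2=\|T^h\sigma_i-\sigma_i\|_2\le2\epsilon_l,
\]
so every weak limit of $v_i'$ is invariant and has mean zero.

By \eqref{setup}, $\prod_i(1+\delta v_i(z_i))$ is within $2\epsilon_l$ of a $Y_l^k$-measurable function in $L^2(E_l)$. This product equals $1+\delta\sum_iv_i(z_i)+O\big(\delta^2\sum_{i\ne j}|v_i(z_i)v_j(z_j)|\big)$. The functions $\delta|v_i|^2$ are bounded in $L^2$ and tend to $0$ in $L^1$. Since $P_{ij}$ is compact,
\[
\|\delta\,v_i(z_i)v_j(z_j)\|_2^2=\big\langle P_{ij}(\delta|v_i|^2),\delta|v_j|^2\big\rangle\to0 .
\]
Dividing by $\delta$ and using \eqref{orth}, we obtain
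\begin{equation}\label{cancel}
\Big\|\sum_iv_i'(z_i)\Big\|_{L^2(E_l)}\to0 .
\end{equation}

We show that the cross terms in the square of \eqref{cancel} tend to $0$. Let $i\ne j$. By compactness, $\|P_{ij}(|v_i'|1_{\{|v_i'|>L\}})\|_2\to0$ as $L\to\infty$, uniformly in $l$. So the products $v_i'(z_i)\overline{v_j'(z_j)}$ are uniformly integrable. We may therefore replace $1_{E_l}$ by $1_E$, then by $\E[1_E\mid z_i,z_j]$, and then, up to a small error, by a finite sum of bounded products $\varphi(z_i)\varphi'(z_j)$. For these the integrals tend to $0$, because $\|P_{ij}(\varphi v_i')\|_2\to0$.

The diagonal terms sum to $\lambda(E_l)\sum_i\|v_i'\|_2^2\ge\lambda(E_l)/2$. This contradicts \eqref{cancel}.
\end{proof}

\appendix
\section{Appendix}

\subsection{A lemma on multilinear forms}

\begin{Lemma}\label{linalg}
Let $k\ge3$, and let $M_i\colon H_i\to H_i'$, $1\le i\le k$, be random contractions between separable Hilbert spaces, any $k-1$ of which are independent. Let $\Lambda$ and $\Lambda'$ be non-random bounded multilinear forms on $\prod H_i$ and $\prod H_i'$. Suppose that fixing all but two arguments of $\Lambda$ leaves a Hilbert--Schmidt form. Suppose also that almost surely, for all non-empty proper $I$,
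\begin{equation}\label{star2}
\Lambda\big((M_i^*g_i)_{i\in I},(f_j)_{j\notin I}\big)=\Lambda'\big((g_i)_{i\in I},(M_jf_j)_{j\notin I}\big),
\end{equation}
and that $M_1N_1(\Lambda)\ne0$ with positive probability. Then there are unit vectors $f_i,g_i$ such that $\Lambda(f_1,\ldots,f_k)\ne0$ and $M_if_i\in S^1g_i$ almost surely.
\end{Lemma}

\begin{proof}
Taking $I=\{i\}$ and its complement in \eqref{star2} shows that $M_i$ and $M_i^*$ respect the decompositions $N_i\oplus N_i^\perp$ attached to the two forms. So we may assume that both forms are non-degenerate in every position.

Put $Q_i=M_i^*M_i$. Taking $g_i=M_if_i$ gives, for all non-empty proper $I$,
\begin{equation}\label{Q}
\Lambda\big((Q_if_i)_{i\in I},(f_j)_{j\notin I}\big)=\Lambda'(M_1f_1,\ldots,M_kf_k).
\end{equation}
Compare $I=\{i\}$ with $I=\{j\}$. The operator $Q_i$ can be moved to position $j$, where it becomes $Q_j$. By independence, $Q_i$ is almost surely constant. Comparing with $I=\{i,j\}$ gives $Q_i^2=Q_i$. Symmetrically, $M_iM_i^*$ is a constant projection.

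Thus $M_i$ is a unitary from the range $E_i$ of $Q_i$ onto a fixed subspace, and $E_1\ne0$. If one argument of $\Lambda$ lies in its space $E_i$, then the others can be projected to theirs. So $\Lambda$ is non-degenerate on $\prod E_i$. There, by \eqref{Q}, it equals $\Lambda'(M_1\cdot,\ldots,M_k\cdot)$.

Fix $i$. For $j\ne i$, let $\cG_j$ be the group of unitaries $V$ of $E_i$ for which some unitary $V'$ of $E_j$ makes $(V,V')$, acting in positions $i$ and $j$, preserve $\Lambda$. Let $(\tilde M_l)$ be a copy of $(M_l)$ that agrees with it outside $\{i,j\}$ and is conditionally independent given those coordinates. Then $\tilde M_i$ is an independent copy of $M_i$, and $\tilde M_i^*M_i\in\cG_j$.

Let $i,j,j'$ be distinct. The commutator of symmetries supported on $\{i,j\}$ and $\{i,j'\}$ is supported on $\{i\}$, and so it is trivial by non-degeneracy. Hence $\cG=\cG_j\cap\cG_{j'}$ is abelian. It contains $\tilde M_i^*M_i$ almost surely.

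Fixing the arguments outside $\{i,j\}$ gives a compact operator $L\colon E_i\to E_j^*$, and $\cG$ commutes with $L^*L$. These operators $L$ have no common kernel. So $E_i$ is spanned by finite-dimensional $\cG$-invariant subspaces, and hence by joint eigenvectors of $\cG$. A joint eigenvector $f$ satisfies $M_if\in S^1\tilde M_if$ almost surely. So $M_if\in S^1g$ almost surely for a fixed $g$ of the same norm. As $\Lambda\ne0$ on $\prod E_i$, the lemma follows.
\end{proof}

\subsection{An example regarding Property (W)}

\begin{Proposition}\label{example}
There are integer sequences $a_0=0,a_1,a_2,a_3$ such that $\xi(a_i(n)-a_j(n))$ is uniformly distributed mod $1$ for all irrational $\xi$ and all $i\ne j$, but the conclusion of Theorem \ref{A}(i) fails.
\end{Proposition}

\begin{proof}
Let $M_j=4^{j+3}$ and $Q_j=M_1\cdots M_j$. Expand $n$ in the mixed radix system whose $j$-th digit is a triple $(d,d',\epsilon)\in\{0,\ldots,M_j-1\}^2\times\{0,1\}$, with $(0,0,0)$ as the zero digit. Define $b_0(n),\ldots,b_3(n)$ by letting their digits at the place $Q_{j-1}$ be $(d,d,d',d')$ if $\epsilon=0$, and $(d,d',d',d)$ if $\epsilon=1$. Put $a_i=b_i-b_0$.

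For irrational $\xi$, let $x_j=|M_j^{-1}\sum_{d<M_j}e(\xi dQ_{j-1})|>0$. Then $\prod_jx_j=0$. Consider a complete block of $n$'s in which the first $J$ digits vary. The average of $e(\xi(a_i-a_{i'}))$ over it has modulus at most $\prod_{j\le J}\frac12(1+x_j^2)$, which tends to $0$. This proves uniform distribution.

Let $Y$ be the odometer with digits $0\le y_j<M_j$. Put $s_j(y)=1$ if $y_j<M_j/2$, and $s_j(y)=-1$ otherwise. Let $X=Y\times\{\pm1\}$ be the extension by the cocycle $\prod_js_j(y+1)s_j(y)$, and let $f$ be its second coordinate. Carries change a digit by at most $1$. So $\prod_is_j(y+b_i(n))=1$ outside a set of $y$ of measure $4/M_j$. Consequently
\[
\int\prod_{i=0}^3T^{a_i(n)}f\,d\mu\ge1-8\sum_jM_j^{-1}>\frac12\qquad\text{for all }n.
\]

It remains to show that $f$ is uniform. Suppose not. Then either the cocycle is a coboundary, or $X$ is ergodic and $X=\cZ(X)$, as in the proof of Proposition \ref{abelian}. In the latter case the connected groups in \ref{N3} are trivial, because $X$ is a two-point extension of a rotation. Either way $X$ has discrete spectrum, and its eigenvalues are roots of unity of $2$-power order. So $T^{Q_j/4}f\to f$. But adding $Q_j/4$ changes $s_j$ with probability $1/2$, and changes some other $s_{j'}$ with probability $o(1)$. Hence $\int f\cdot T^{Q_j/4}f\,d\mu\to0$, a contradiction.
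\end{proof}

\end{document}
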